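# Two variables per inequality in Õ(mn) time and linear space: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karczmarz proved that a monotone system of $m$ linear inequalities in $n$ variables, with two variables per inequality, can be solved in $\tilde O(mnh+(n/h)^3)$ time and $O(m)+\tilde O(n^2/h)$ space, for any $h\in[1,n]$. We give a short, self-contained proof. The argument also removes the trade-off: one Las Vegas algorithm takes $\tilde O(mn)$ time and $O(m)$ space.

## 1. Introduction

A *monotone 2VPI system* is given by a directed multigraph $(V,E)$ with $n$ vertices and $m$ edges. Each edge $e=uv$ stands for the inequality
$$x_u\le f_e(x_v),\qquad f_e(\xi)=c_e+\gamma_e\xi,\quad \gamma_e>0 .$$
Loops are allowed, and they express bounds on single variables. We assume that every variable occurs in some inequality.

To *solve* the system is to report that it is infeasible, or else to compute its pointwise maximal solution
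$$x^{\max}_v=\sup\{x_v: x\in\mathbb R^V \text{ is a solution}\}\in\mathbb R\cup\{\infty\}.$$
Arithmetic operations, comparisons and random choices have unit cost. The notation $\tilde O$ hides powers of $\log m$.

### Previous results

Megiddo [11] gave the first strongly polynomial algorithm, with running time $\tilde O(mn^3)$. Hochbaum and Naor [7] obtained $O(mn^2\log m)$ deterministically. Cohen and Megiddo [3] obtained $\tilde O(mn+n^3)$ with randomization and $O(m+n^2)$ space. Dadush, Koh, Natura and Végh [4] gave a slower label-correcting algorithm. The best general bound we know of is the main theorem of [8].

> **Theorem (Karczmarz).** For every $h\in[1,n]$, a Las Vegas algorithm solves a monotone 2VPI system in $\tilde O(mnh+(n/h)^3)$ time, in expectation and with high probability, using $O(m)+\tilde O(n^2/h)$ space.

The best choice of $h$ gives time $\tilde O(mn+n^{3/2}m^{3/4})$. Better bounds are known in special cases. Time $O(mn)$ suffices when all $\gamma_e$ equal one number $\gamma<1$ [10]. Shortest paths, the case $\gamma_e\equiv1$, can be computed in time $m^{1+o(1)}$ [6].

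### What is new

**Theorem 1.** *A Las Vegas algorithm solves a monotone 2VPI system in $O(mn\log^{10}m)$ time, in expectation and with high probability, using $O(m)$ space. Its answer is always correct, including the answer "infeasible".*

This implies Karczmarz's theorem for all $h$ at once. By standard reductions (see [4, 10]), the same bounds hold for general 2VPI feasibility and for deterministic Markov decision processes with arbitrary discount factors. We have not optimized the power of the logarithm.

The proof in [8], the only one we know, rests on five components:

- Shostak's characterization of $x^{\max}$ [14];
- the $\tilde O(mn+n^3)$ algorithm of [3];
- the procedure of [3] for locating many values at once;
- a new analysis of an algorithm of Restrepo and Williamson [13];
- a separate parametric search for short cycles.

The proof below invokes none of these, and no other cited result. It treats short and long cycles alike, and it needs only Bellman–Ford iterations and elementary sampling.

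### The idea

We repeatedly square the Bellman–Ford operator, allowing only a shrinking random set of hubs as midpoints. We never store the resulting matrices. After $i$ squarings, one column can be recomputed in time $\tilde O(2^im)$, and only about $n/2^i$ columns matter.

The matrix entries are piecewise linear functions. We narrow an interval for each variable until all the entries that matter are linear. The diagonal entries then give the upper bounds implied by cycles, and one more Bellman–Ford run finishes.

Several ingredients are borrowed. Cycle bounds, and testing a value against them, go back to [14, 1, 11]. Repeated squaring over shrinking intervals, and sampling from a pool of guesses, appear in [3]. Giving long searches to only a few random vertices is from [8]; for hub sets see [15, 9]. Intersecting the two extreme lines of an envelope is due to Eisner and Severance [5], and the random halving argument is in the style of [2, 12]. The new points are the short analysis in Lemma 4 and the squaring without stored matrices in Sections 4 and 5.

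## 2. It suffices to capture one cycle

Add the trivial loop $x_v\le x_v$ at every vertex. We may then assume $m\ge n\ge2$.

For a walk $P=e_1\cdots e_k$ from $u$ to $v$, put $f_P=f_{e_1}\circ\dots\circ f_{e_k}$. This is an increasing affine function, and every solution has $x_u\le f_P(x_v)$. The Bellman–Ford operator on $(\mathbb R\cup\{\infty\})^V$ is
$$T(x)_u=\min_{e=uv}f_e(x_v).$$
Thus $T^k(x)_u$ is the minimum of $f_P(x_v)$ over all $v$ and all walks $P$ from $u$ to $v$ with at most $k$ edges. We have $T(x)\le x$, with equality for solutions.

Let $W$ be a closed walk at $v$ with $f_W(\xi)<\xi$. Since $x_v\le f_W(x_v)$, every solution satisfies
$$x_v<\xi\ \text{ if $f_W$ has slope}<1,\qquad x_v>\xi\ \text{ otherwise.}\tag{1}$$

A simple cycle $C$ is *contracting* if $\prod_{e\in C}\gamma_e<1$. Read such a cycle as a closed walk at $v\in C$, and let $\phi_v(C)$ be the fixed point of $f_C$. Then $f_C(\xi)<\xi$ exactly when $\xi>\phi_v(C)$. If $P$ is the path from $v$ to $w$ along $C$, then $\phi_v(C)=f_P(\phi_w(C))$.

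The algorithm keeps bounds $\ell_v$ and $y_v$, initially $-\infty$ and $+\infty$, and only ever tightens them. They are always *valid*: every solution has $\ell_v<x_v\le y_v$ for all $v$. The update $y\leftarrow T(y)$ preserves validity. **If ever $y_v\le\ell_v$, the algorithm halts and reports "infeasible".**

A contracting cycle $C$ is *captured* if $y_v\le\phi_v(C)$ for all $v\in C$.

**Lemma 2.** *Given valid bounds, in $O(mn)$ time and $O(m)$ space one can either solve the system or find a contracting cycle that is not captured.*

*Proof.* Start from $x_v=\min(y_v,M)$, where $M$ is a symbol for a large number. All values will be affine functions of $M$, and we compare them as $M\to\infty$. Make $n$ passes over the edges. Whenever an edge $e=uv$ has $f_e(x_v)<x_u$, set $x_u\leftarrow f_e(x_v)$ and make $e$ the *pointer* of $u$. Any given solution stays coordinatewise at most $x$ when $M$ is large.

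If the last pass changes nothing, then $x$ is a solution for all large $M$. Hence $x^{\max}=\lim_{M\to\infty}x$.

Suppose the last pass changes a vertex. A vertex last changed in pass $r\ge2$ points to a vertex last changed in pass $r-1$ or later. We can therefore follow $n$ pointers in succession, and so find a simple cycle $C$ of pointers.

Every pointer $e=uv$ has $f_e(x_v)\le x_u$, because $x_v$ only decreases. The inequality is strict for the edge of $C$ entering the vertex of $C$ that changed last. Hence $f_C(x_v)<x_v$ for $v\in C$.

If $C$ is contracting, then $\phi_v(C)<x_v\le y_v$, so $C$ is not captured. Otherwise, by (1), any solution would exceed $x$ at $v$ for all large $M$. This is impossible, so the system is infeasible. ∎

**Proposition 3.** *There is a randomized procedure* Trial *that takes $O(mn\log^9m)$ time and $O(m)$ space and keeps the bounds valid. For any valid starting bounds and any fixed contracting cycle $C$, with probability at least $1/2$ it captures $C$ or halts with "infeasible".*

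*Proof of Theorem 1 from Proposition 3.* Alternate Trial and Lemma 2 until the system is solved. For each vertex $v$ on a contracting cycle, fix such a cycle minimizing $\phi_v$. Once these at most $n$ cycles are captured, all contracting cycles are captured, and Lemma 2 solves the system. So more than $r$ trials are needed with probability at most $n2^{-r}$. ∎

The rest of the paper proves Proposition 3. Halting with "infeasible" counts as success throughout.

## 3. Narrowing intervals

Let $d=\lceil\log_2n\rceil$ and $L=\lceil c\log_2m\rceil$, where $c$ is a sufficiently large constant.

A trial orders the vertices uniformly at random. For $0\le i\le d$, let $S_i$ consist of the first $\lceil n/2^i\rceil$ vertices. Then $S_0=V$ and $2^i|S_i|\le3n$. The *level* of a vertex is the largest $i$ for which $S_i$ contains it.

The trial also keeps a nonempty open interval $I_v=(a_v,b_v)$ for each vertex. These intervals start as $\mathbb R$, only shrink, and always satisfy $y_v\le b_v$.

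### The fixed cycle

For the analysis only, fix a contracting cycle $C$. Call the order *good* if, for each $i\le d$, every set of $2^iL$ consecutive vertices of $C$ meets $S_i$. One such set is missed with probability at most $(1-2^iL/n)^{n/2^i}\le e^{-L}$. So the order is good except with probability at most $(d+1)ne^{-L}$.

Let $w$ be the first vertex of $C$ in the order, let $j$ be its level, and read $C$ as a closed walk at $w$. Define the integers
$$k_i=2^iL(L-i/2),\qquad\text{so that}\quad k_0=L^2,\quad k_{i+1}=2k_i-2^iL .$$
For a good order,
$$|C|\le k_j\le 2^jL^2. \tag{2}$$
Indeed, if $j=d$ then $k_j\ge n$. Otherwise $C$ misses $S_{j+1}$, so $|C|<2^{j+1}L\le k_j$.

Put $p=\max(\phi_w(C),\ell_w)$. This quantity can only increase as the trial runs. Our aim is to reach $y_w\le p$. On the way we want to maintain the following property, which holds initially:
$$a_v\le f_P(p)\quad\text{for every $v$ and every walk $P$ from $v$ to $w$ with at most $n$ edges.}\tag{3}$$

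### Cutting at many points at once

A *guess* is a pair $(v,\xi)$ with $\xi\in I_v$. It is *live* if $\xi<y_v$, and *dead* otherwise. A *pool* is a fixed list of at most $2n^2$ guesses that can be enumerated in $O(mnL^2)$ time and $O(m)$ space. We never store a pool; we enumerate it again whenever it is needed.

**Cut(pool).** Perform $32L^2$ rounds of the following four steps.

1. Choose $q\in\{1,\dots,L\}$ uniformly. Sample each live guess independently with probability $2^{-q}$. Let $z_v$ be the largest value sampled at $v$, or $-\infty$ if there is none.
2. Repeat $n$ times, for all $v$ simultaneously: $z_v\leftarrow\max_{e=uv}f_e^{-1}(z_u)$.
3. For each $v$ with $z_v>-\infty$, minimize $f_W(z_v)$ over the closed walks $W$ at $v$ with at most $2^iL^2$ edges, where $i$ is the level of $v$. If the minimum is less than $z_v$, apply (1) to a minimizer: set $y_v\leftarrow\min(y_v,z_v)$ if its slope is less than $1$, and set $\ell_v\leftarrow\max(\ell_v,z_v)$ otherwise.
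4. Set $y\leftarrow T^n(y)$.

After the last round, find the largest live value and the smallest dead value guessed at each vertex $v$. Where they exist, make them the new $a_v$ and $b_v$, respectively.

**Lemma 4.** Cut *takes $O(mnL^5)$ time and $O(m)$ space. It keeps the bounds valid, the intervals nonempty, and $y\le b$. Afterwards $\xi\notin I_v$ for every $(v,\xi)$ in the pool. If the order is good, it preserves (3) except with probability at most $2n^2e^{-L}$.*

*Proof.* Step 3 at a vertex of level $i$ consists of $2^iL^2$ Bellman–Ford iterations that carry slopes along with values. A round therefore costs $O(mnL^2+\sum_i|S_i|2^iL^2m)=O(mnL^3)$. Validity follows from (1). The statements about the intervals hold because live values at $v$ are below $y_v$ and dead ones are not.

For a guess $g=(v,\xi)$, let $\lambda(g)$ be the maximum of $f_P^{-1}(\xi)$ over walks $P$ from $v$ to $w$ with at most $n$ edges, or $-\infty$ if there is no such walk. After step 2, $z_w$ is the largest $\lambda$-value of a sampled guess.

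Call $g$ *bad* if it is live and $\lambda(g)>p$. A guess that is not bad never becomes bad. If no bad guess remains at the end, then (3) is preserved.

Suppose a round starts with $N\ge1$ bad guesses. With probability $1/L$ we have $2N\le2^q<4N$. In that case exactly one bad guess is sampled with probability
$$N2^{-q}(1-2^{-q})^{N-1}\ge1/8 .$$
Condition on this event. The sampled bad guess $g$ is uniform among the bad guesses, and $z_w=\lambda(g)>p$. Thus $f_C(z_w)<z_w$. By (2), step 3 at $w$ then ensures one of two things.

- **$\ell_w\ge\lambda(g)$.** Then no guess with $\lambda$-value at most $\lambda(g)$ is still bad.
- **$y_w\le\lambda(g)$.** Then each guess $(v,\xi)$ with $\lambda$-value at least $\lambda(g)$ has a walk $P$ of at most $n$ edges with $f_P(y_w)\le\xi$. It is dead after step 4.

So if $g$ has rank $r$ among the bad guesses sorted by $\lambda$, at least $\min(r,N+1-r)$ of them stop being bad. The average of this over $r$ is at least $N/4$.

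Each round therefore multiplies the expected number of bad guesses by at most $1-1/(32L)$. At the end, the expectation is at most $2n^2e^{-L}$. ∎

## 4. Making an operator linear

We use two kinds of basic maps on $(\mathbb R\cup\{\infty\})^V$. An empty minimum is $\infty$.

- For $R\subseteq E$, the map $T_R$ is defined like $T$, using only the edges in $R$.
- A *clamp* is given by a set $R\subseteq V$ and nonempty closed intervals $J_u\subseteq\mathbb R$ for $u\in R$. It moves each finite coordinate $x_u$ with $u\in R$ to the nearest point of $J_u$. It sets all other coordinates to $\infty$.

An *operator* of *length* $k$ is a composition of $k$ basic maps. Operators are monotone, fix the all-$\infty$ vector, and preserve coordinatewise minima.

The *entry* $A[s,t](\xi)$ is coordinate $s$ of $A(x)$, where $x_t=\xi$ and all other coordinates of $x$ are $\infty$. Because minima are preserved,
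$$A(x)_s=\min_tA[s,t](x_t),\qquad (AB)[s,t]=\min_uA[s,u]\circ B[u,t].\tag{4}$$
On $\mathbb R$, each entry is either identically $\infty$, or continuous, nondecreasing and piecewise linear.

A *line* is an affine function or the constant $\infty$. We call $A$ *straight on $S$* if $A[s,t]$ agrees with a line on $I_t$ for all $s\in V$ and $t\in S$. Shrinking the intervals preserves straightness.

**Computing entries.** Fix $t$. Run $A$ with an indeterminate $\xi$ at $t$ and $\infty$ elsewhere, storing every intermediate value as a line in $\xi$. Resolve each comparison as it would go for $\xi$ just above $a_t$, or for $\xi\to-\infty$ if $a_t=-\infty$. This gives the first line of $A[s,t]$ on $I_t$, for every $s$. The last lines are found in the same way at $b_t$. If $A$ has length $O(2^iL^2)$, doing this for each $t\in S_i$ in turn takes $O(mnL^2)$ time and $O(m)$ working space.

Now let $U$ be a set of at most $m$ indices. Let $(B^R)_{R\subseteq U}$ be operators of length $O(2^iL^2)$ such that
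$$B^R=\min_{u\in R}B^{\{u\}},\qquad\text{and each $B^{\{u\}}$ is straight on $S_i$.}\tag{5}$$
For $t\in S_i$, the entry $B^R[s,t]$ is then a lower envelope of lines on $I_t$. If its first and last lines on $I_t$ differ, they meet at a point $\xi\in I_t$, and we call $(t,\xi)$ a *crossing* of $B^R$. The crossings form a pool. There are none exactly when $B^R$ is straight on $S_i$.

**Straighten.**

1. Put $R_0=U$. For $r=0,\dots,L-1$, form $R_{r+1}$ by keeping each element of $R_r$ independently with probability $1/2$.
2. For $r=L-1,\dots,0$, repeat $2L$ times: call Cut on the current crossings of $B^{R_r}$.
3. If $B^U$ still has a crossing, abandon the trial.

The sets $R_r$ are stored using one integer per element of $U$. Unless the trial is abandoned, $B^U$ ends up straight on $S_i$.

**Lemma 5.** *Under (5),* Straighten *abandons the trial with probability at most $2Lm^32^{-L}$.*

*Proof.* For each $s\in V$ and $t\in S_i$, extend the lines $B^{\{u\}}[s,t]$ from $I_t$ to all of $\mathbb R$. These lines are fixed before the sets $R_r$ are drawn. Let $F_r$ be the lower envelope, on $\mathbb R$, of the lines indexed by $R_r$. Label each of its at most $m$ linear pieces with one index that defines it. A piece *survives* if its label lies in $R_{r+1}$.

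Except with probability at most $m2^{-L}+Ln^2m2^{-L}$, both of the following hold:

- $R_L$ is empty;
- for all $s$, $t$ and $r<L$, any $L$ consecutive pieces of $F_r$ include a survivor.

Assume this. Then $B^{R_L}\equiv\infty$ is straight. Suppose $B^{R_{r+1}}$ is straight when stage $r$ begins, and fix $s$ and $t$. Since $F_{r+1}\ge F_r$, a surviving piece of $F_r$ also lies on $F_{r+1}$. So at most one surviving piece meets $I_t$, and hence fewer than $2L$ pieces of $F_r$ meet $I_t$.

While at least two pieces meet $I_t$, the crossing lies between the first and the last of them. After Cut, the open interval $I_t$ lies on one side of the crossing, so it has lost one of these two pieces. Thus $2L$ cuts make $B^{R_r}$ straight. By induction, $B^U=B^{R_0}$ becomes straight. ∎

## 5. The trial

**Trial.**

1. Draw the random order, and set $I_v=\mathbb R$ for all $v$.
2. For $k=1,\dots,L^2$, Straighten the family $(T_RT^{k-1})_{R\subseteq E}$ on $S_0$. Put $A_0=T^{L^2}$.
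3. For $i=0,\dots,d$, do the following, omitting (b) and (c) when $i=d$.

   **(a)** For each $v\in S_i$, store the closure $J_{i,v}\subseteq\mathbb R$ of the current interval $I_v$, and set
   $$y_v\leftarrow\min\Bigl(y_v,\ \sup\bigl(\{a_v\}\cup\{\xi\in J_{i,v}:\xi\le A_i[v,v](\xi)\}\bigr)\Bigr).$$

   **(b)** Call Cut on the guesses $(t,\xi)$, $t\in S_i$, at which a nonconstant line $A_i[u,t]$, $u\in S_i$, takes the value of an endpoint of $J_{i,u}$.

   **(c)** For $R\subseteq S_i$, let $K_{i,R}$ be the clamp with intervals $(J_{i,u})_{u\in R}$. Straighten the family $(A_iK_{i,R}A_i)_{R\subseteq S_i}$ on $S_{i+1}$. Put
   $$A_{i+1}=A_i\,K_{i,S_i}\,A_i .$$
4. Set $y\leftarrow T^n(y)$.

*Proof of Proposition 3.* Write $\kappa_{i,u}$ for the map that sends a real number to the nearest point of $J_{i,u}$ and fixes $\infty$.

**Each $A_i$ is straight on $S_i$.** It suffices to verify (5) at each call of Straighten. Its first part holds because operators preserve minima.

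In step 2, $T^{k-1}$ is already straight, starting from the identity $T^0$. For an edge $e=uv$, each entry of $T_{\{e\}}T^{k-1}$ is either $\infty$ or of the form $f_e\circ T^{k-1}[v,t]$. Both are lines on $I_t$.

In step 3(c),
$$(A_iK_{i,\{u\}}A_i)[s,t]=A_i[s,u]\circ\kappa_{i,u}\circ A_i[u,t].$$
After step (b), the values of the line $A_i[u,t]$ on $I_t$ lie all inside $J_{i,u}$, all below it, or all above it. So on $I_t$, the function $\kappa_{i,u}\circ A_i[u,t]$ is either $\infty$ or a line with values in $J_{i,u}$. On $J_{i,u}$, the entry $A_i[s,u]$ is a line, by straightness and continuity. The composition is therefore a line on $I_t$.

**Time and space.** The operator $A_i$ has length $O(2^iL^2)$. We apply it by unfolding its recursive definition. This needs only the stored intervals, of which there are $\sum_i|S_i|=O(n)$.

By straightness, step (a) solves one linear inequality per vertex, and the guesses in step (b) form a pool. The running time is dominated by $O(L^4)$ calls of Cut. So a trial takes $O(mnL^9)$ time and $O(m)$ space.

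**The bounds stay valid.** Only step (a) remains to be checked. Let $x$ be a solution. Since $x\le y\le b$ whenever intervals are stored, no clamp lowers a coordinate of $x$. Also $T(x)=x$. By monotonicity, $A_i(x)\ge x$, and then (4) gives $x_v\le A_i[v,v](x_v)$. Either $x_v\le a_v$ or $x_v\in J_{i,v}$. In both cases $x_v$ is at most the supremum in step (a).

**The cycle $C$ is captured.** Consider the event that the order is good, (3) always holds, and the trial is not abandoned. By Lemmas 4 and 5 and a union bound, it fails with probability $O(L^4m^32^{-L})$. This is at most $1/2$ when $c$ is large. Assume that the event holds and that the algorithm does not halt.

Consider the moment when step (a) is executed for $i=j$, and take any $\xi>p$. Write $C=v_0v_1\cdots v_{|C|}$ with $v_0=v_{|C|}=w$. Let $\xi_r=f_P(\xi)$, where $P$ is the part of $C$ from position $r$ to the end. By (3), and because left endpoints only increase, $\xi_r$ is at least the left endpoint of every interval stored for $v_r$ so far. Thus no clamp raises it: $\kappa_{i,v_r}(\xi_r)\le\xi_r$ whenever $i\le j$ and $v_r\in S_i$.

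We claim that, for $i\le j$ and positions $r,r'$,
$$A_i[v_r,v_{r'}](\xi_{r'})\le\xi_r\qquad\text{whenever }0\le r'-r\le k_i\text{ and }v_{r'}\in S_i. \tag{6}$$
For $i=0$ this holds because $A_0=T^{k_0}$.

For the induction step, let $0\le r'-r\le k_{i+1}=2k_i-2^iL$ and $v_{r'}\in S_{i+1}$. There is a position $q\in[r,r']$ that is within $k_i$ of both ends and has $v_q\in S_i$:

- If $r'-r\le k_i$, take $q=r'$.
- Otherwise the positions $r'-k_i,\dots,r+k_i$ lie strictly between $r$ and $r'$, and there are more than $2^iL$ of them. The good order supplies $q$ among them.

By (4), monotonicity, and two uses of the induction hypothesis,
$$A_{i+1}[v_r,v_{r'}](\xi_{r'})\le A_i[v_r,v_q]\Bigl(\kappa_{i,v_q}\bigl(A_i[v_q,v_{r'}](\xi_{r'})\bigr)\Bigr)\le A_i[v_r,v_q](\xi_q)\le\xi_r .$$
This proves (6).

By (2), we may apply (6) to the whole cycle. This gives
$$A_j[w,w](\xi)\le f_C(\xi)<\xi\qquad\text{for every }\xi>p .$$
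Also $a_w\le p$, by (3) for the empty walk. So step (a) achieves $y_w\le p=\max(\phi_w(C),\ell_w)$.

Since the algorithm does not halt, $y_w>\ell_w$, and therefore $y_w\le\phi_w(C)$. For $v\in C$, let $P$ be the path from $v$ to $w$ along $C$. After step 4 we have $y_v\le f_P(\phi_w(C))=\phi_v(C)$. So $C$ is captured. This proves Proposition 3, and with it Theorem 1. ∎

**Remark (size of numbers).** Every finite line computed in a trial is either a walk function $f_W$ with $|W|=O(nL^2)$, or a constant obtained by applying such a function to a stored endpoint. Hence every new guess or bound is either the intersection point of two walk functions, or comes from a single earlier number by applying $O(nL^2)$ maps $f_e^{\pm1}$. On rational input, bit lengths therefore grow only additively, by a polynomial amount per step. So the algorithm is strongly polynomial.

## References

1. B. Aspvall and Y. Shiloach. A polynomial time algorithm for solving systems of linear inequalities with two variables per inequality. *SIAM J. Comput.* 9 (1980).
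2. K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.* 4 (1989).
3. E. Cohen and N. Megiddo. Improved algorithms for linear inequalities with two variables per inequality. *SIAM J. Comput.* 23 (1994).
4. D. Dadush, Z. K. Koh, B. Natura and L. A. Végh. An accelerated Newton–Dinkelbach method and its application to two variables per inequality systems. *Math. Oper. Res.* 48 (2023).
5. M. J. Eisner and D. G. Severance. Mathematical techniques for efficient record segmentation in large shared databases. *J. ACM* 23 (1976).
6. I. M. Hair, G. Z. Li, J. Li and J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346 (2026).
7. D. S. Hochbaum and J. Naor. Simple and fast algorithms for linear and integer programs with two variables per inequality. *SIAM J. Comput.* 23 (1994).
8. A. Karczmarz. Improved strongly polynomial algorithms for deterministic MDPs, 2VPI feasibility, and discounted all-pairs shortest paths. *SODA* 2022; arXiv:2110.15070.
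9. A. Karczmarz and P. Sankowski. A deterministic parallel APSP algorithm and its applications. *SODA* 2021; arXiv:2101.02311.
10. O. Madani, M. Thorup and U. Zwick. Discounted deterministic Markov decision processes and discounted all-pairs shortest paths. *ACM Trans. Algorithms* 6 (2010).
11. N. Megiddo. Towards a genuinely polynomial algorithm for linear programming. *SIAM J. Comput.* 12 (1983).
12. W. Pugh. Skip lists: a probabilistic alternative to balanced trees. *Commun. ACM* 33 (1990).
13. M. Restrepo and D. P. Williamson. A simple GAP-canceling algorithm for the generalized maximum flow problem. *Math. Program.* 118 (2009).
14. R. Shostak. Deciding linear inequalities by computing loop residues. *J. ACM* 28 (1981).
15. J. D. Ullman and M. Yannakakis. High-probability parallel transitive-closure algorithms. *SIAM J. Comput.* 20 (1991).
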